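\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{\sqrt{-1}\,}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\hM}{\widehat M}
\newcommand{\tW}{\widetilde W}
\newcommand{\spn}{\operatorname{span}}

\begin{document}
\title[Dupin hypersurfaces]{Dupin hypersurfaces with constant Lie curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected proper Dupin hypersurface with $g\geq 3$ principal
curvatures and constant Lie curvatures is Lie equivalent to an isoparametric
hypersurface as soon as it is compact or irreducible. No restriction is placed
on $g$ or on the multiplicities. This proves the conjecture of Cecil, Chi and
Jensen on compact Dupin hypersurfaces, and the local conjecture of Cecil and
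Jensen on irreducible ones.

In particular, Chi's theorem that an isoparametric hypersurface with
multiplicities $(3,4)$ in $S^{15}$ is of OT-FKM type remains true, up to Lie
equivalence, for compact or irreducible hypersurfaces on which only the
cross-ratio of the four principal curvatures is constant. The later
classification for all multiplicities extends in the same way to proper Dupin
hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
A hypersurface in the sphere $S^n$ is isoparametric if its principal curvatures
are constant. It is \emph{proper Dupin} if the number $g$ of distinct principal
curvatures is constant and each of them is constant along its own principal
directions; the last requirement is automatic for a principal curvature of
multiplicity at least two. The first class has been studied since
Cartan~\cite{Ca}, who classified it for $g\leq 3$. The second goes back to the
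cyclides of Dupin, and Pinkall~\cite{Pi} showed that it is preserved by the
group of Lie sphere transformations.

M\"unzner~\cite{Mu} proved that an isoparametric hypersurface has $g=1,2,3,4$
or $6$. For $g=4$ the multiplicities are $m_1,m_2,m_1,m_2$, and
Ozeki--Takeuchi~\cite{OT} and Ferus--Karcher--M\"unzner~\cite{FKM} constructed
the examples said to be of OT-FKM type. The work of Cecil, Chi and
Jensen~\cite{CCJ1} left four pairs $(m_1,m_2)$ undecided. Chi~\cite{Ch2} showed
that the pair $(3,4)$ forces OT-FKM type, and then settled the other three
in~\cite{Ch3},~\cite{Ch4}. The case $g=6$ is treated
in~\cite{DN},~\cite{Mi4},~\cite{QT}. No multiplicities remain, so that the way
to strengthen these theorems is to ask less of the principal curvatures.

The cross-ratios of the principal curvatures, four at a time, are invariant
under Lie sphere transformations. They were introduced by Miyaoka~\cite{Mi2}
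and are called the \emph{Lie curvatures}. Pinkall--Thorbergsson~\cite{PT} and
Miyaoka--Ozawa~\cite{MO} found compact proper Dupin hypersurfaces on which they
are not constant. There are also many noncompact examples, called
\emph{reducible}, which are locally Lie equivalent to cylinders, tubes, cones
or hypersurfaces of revolution~\cite{Pi}. Two conjectures assert that there are
no other obstructions to being isoparametric.

The first, due to Cecil, Chi and Jensen~\cite{CCJ4}, is that a compact
connected proper Dupin hypersurface with $g=4$ or $6$ and constant Lie
curvatures is Lie equivalent to an isoparametric one; it is still recorded as a
conjecture in the recent survey~\cite{Ce2}. The second, due to Cecil and
Jensen~\cite{CJ2} (see also~\cite{CCJ2}), is that for $g=4$ irreducibility may
replace compactness. For $g=3$, where there are no Lie curvatures, the
corresponding statements are theorems of Miyaoka~\cite{Mi1} and of Cecil and
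Jensen~\cite{CJ1}. For $g=4$ and $6$, Miyaoka~\cite{Mi2},~\cite{Mi3} reached
the conclusion of the first conjecture under extra hypotheses on how curvature
surfaces intersect, and in~\cite{Mi5} under the hypothesis of constant mean
curvature. Cecil and Jensen~\cite{CJ2} proved the second conjecture when all
multiplicities are one. Cecil, Chi and Jensen~\cite{CCJ2} treated $g=4$ with
multiplicities $m,m,1,1$, assuming in the irreducible case that the cross-ratio
is $-1$. Li, Qing and Wang~\cite{LQW} obtained classifications under the
stronger assumption that the M\"obius or the Laguerre curvatures are constant.

The purpose of this paper is to prove both conjectures, for every $g\geq 3$ at
once. We show (Theorem~\ref{main}) that \emph{a connected proper Dupin
hypersurface with $g\geq 3$ and constant Lie curvatures, if compact or
irreducible, is Lie equivalent to an isoparametric hypersurface.} Thus, for
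$g=4$, the constancy of one function can take the place of the constancy of
four in the theorems of~\cite{CCJ1},~\cite{Ch2},~\cite{Ch3},~\cite{Ch4}. Those
theorems are used, and not reproved, to identify the resulting isoparametric
hypersurface; the proof of Theorem~\ref{main} is independent of them.

The proof rests on an inequality: two spheres tangent to the hypersurface, and
lying between the same two consecutive curvature spheres, have radii that
differ by at most the distance between their centers. Constant Lie curvatures
single out, at each point, a subspace of signature $(2,2)$ in $\R^{n+1,2}$. The
inequality forces this subspace to be shared by $g$ further points, and this
rigidity produces the Lie sphere transformation we want
(Proposition~\ref{plan}). To obtain the inequality from a merely local
hypothesis, we show that in the irreducible case each curvature surface extends
to a whole sphere with at most one point removed, which is enough for a degree
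argument.

Several ingredients have precedents. The subspace of signature $(2,2)$ comes
from the second order frames of~\cite{CJ2}. The configuration in
Lemma~\ref{polygon} is a Lie geometric form of the polygons that Miyaoka found
on certain normal geodesics in the compact case~\cite{Mi1},~\cite{Mi2}. The
iterated sphere bundles of Section~\ref{dist} are modeled on the cycles of Bott
and Samelson~\cite{BS}, which Thorbergsson~\cite{Th} used to prove tautness.
The last step of Proposition~\ref{plan} is Cecil's criterion for Lie
equivalence to an isoparametric hypersurface~\cite{Ce1}.

\section{The background Lie sphere geometry}
We refer to~\cite{Ce1} for the basic notions. Let $V=\C\oplus\R^{n+1}$, with
the form
$$
\langle(\zeta,x),(\zeta',x')\rangle=-\operatorname{Re}(\bar\zeta\zeta')+x\cdot x'
$$
of signature $(n+1,2)$. The Lie sphere transformations are the elements of
$O(V)$. The null vector $(e^{\I t},x)$, $x\in S^n$, represents the oriented
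sphere with center $x$ and radius $t$. If $d$ is the spherical distance, then
\begin{equation}\label{cos}
\langle(e^{\I s},x),(e^{\I t},y)\rangle=\cos d(x,y)-\cos(s-t).
\end{equation}
Let $\Lambda$ be the manifold of null $2$-planes. Each of them consists of the
multiples of the vectors $(e^{\I t},\gamma(t))$ for a unique unit speed
geodesic $\gamma$ of $S^n$. An immersion $\lambda:M^{n-1}\to\Lambda$ is
\emph{Legendre} if $\langle dy,y'\rangle=0$ for all sections $y,y'$ of
$\lambda$. We write $\gamma_p$ for the geodesic of $\lambda(p)$. Our
hypersurfaces are connected, immersed, and equipped with a unit normal field;
the Legendre lift of such a hypersurface is given by its normal geodesics. We
call a hypersurface \emph{Lie equivalent to an isoparametric hypersurface} if
an element of $O(V)$ carries its lift to the lift of an immersion with constant
principal curvatures.

A section $y$ with $y(p)\neq0$ spans a \emph{curvature sphere} at $p$ if
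$dy(X)\in\lambda(p)$ for some $X\neq 0$. Such $X$ are its principal vectors.
When there are $g$ curvature spheres at each point, we write them as
$$
K_j=(e^{\I t_j},\gamma(t_j)),\qquad \cdots<t_0<t_1<\cdots,\qquad t_{j+g}=t_j+\pi,
$$
and call the $t_j$ the \emph{focal times}. For a hypersurface the principal
curvatures are the $\cot t_j$. Let $D_j$ be the principal distribution of
$K_j$, of rank $m_j$. Then $TM=D_1\oplus\cdots\oplus D_g$. If $y$ is not a
curvature sphere, then $dy$ maps $TM$ isomorphically onto the Euclidean bundle
$\lambda^\perp/\lambda$, and the images of the $D_j$ are mutually orthogonal.
The Dupin condition says that $K_j$ is constant along $D_j$.

We quote two results. The first is due to Cecil, Chi and Jensen~\cite{CCJ3},
and the second to Pinkall~\cite{Pi} (see also~\cite[pp.~141--148]{Ce1}).

\begin{proposition}\label{analytic}
A proper Dupin hypersurface is real analytic.
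\end{proposition}

\begin{proposition}\label{pinkall}
A connected proper Dupin hypersurface is reducible if and only if some $K_i$
takes its values in a linear subspace of $V$ of codimension two.
\end{proposition}

From now on $M$ is a proper Dupin hypersurface with $g\geq 3$ and constant Lie
curvatures; the last condition is empty if $g=3$.

Consider all germs of analytic proper Dupin Legendre submanifolds of $\Lambda$
with $g$ curvature spheres, each with a numbering of its focal times as above.
With the sheaf topology they form an analytic manifold, which is Hausdorff by
analyticity. Let $\hM$ be the connected component that receives the germs of
$M$. It carries a Legendre immersion, again called $\lambda$, and global
analytic functions $t_j$. Its Lie curvatures are constant by analytic
continuation. We work on $\hM$.

Let $U$ be a real plane with an area form $[\cdot,\cdot]$. Since the
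cross-ratios are constant, there are fixed vectors $u_j\in U$, with
$u_{j+g}=-u_j$ and $[u_i,u_j]>0$ for $i<j<i+g$, and a smooth family of
isomorphisms
$$
Y_p:U\to\lambda(p),\qquad Y_p(u_j)\in\R_+K_j(p)\quad\text{for all }j.
$$
The frame $Y$ is unique up to a positive function. Define a $1$-form $\rho$ by
$dY(u_j)(X)=\rho(X)Y(u_j)$ for $X\in D_j$. For such $X$ the linear map
$dY(X)-\rho(X)Y$ kills $u_j$. Therefore
\begin{equation}\label{frame}
dY(u)=\rho\,Y(u)+\sum_{j=1}^g[u_j,u]\,e_j,
\end{equation}
where $e_j$ is a $1$-form that vanishes on the other principal distributions
and maps $D_j$ isomorphically onto a subspace $E_j\subset\lambda^\perp$. The
$E_j$ are spacelike, mutually orthogonal, and unchanged when $Y$ is rescaled.
Put
$$
E=E_1\oplus\cdots\oplus E_g,\qquad N=E^\perp\supset\lambda.
$$
Then $N$ has signature $(2,2)$. Hence $N(p)$ contains exactly one null plane
through $K_i(p)$ other than $\lambda(p)$. We denote it by $\ell_i(p)$.

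Fix $i$ and $p$. Near $p$ the map $K_i$ factors through an analytic embedding
$\kappa:B\to V$, where $B$ is a ball of dimension $n-1-m_i\geq 2$.
By~\eqref{frame},
$$
\R\kappa\oplus d\kappa(TB)=\R K_i\oplus\bigoplus_{j\not\equiv i}E_j,
$$
where congruences are modulo $g$. So $\kappa$ induces a Riemannian metric on
$B$. Let $\tW_b$ be the orthogonal complement of this space at $b\in B$. The
quotient $W_b=\tW_b/\R\kappa$ is Lorentzian, and at each point over $b$ it
splits as
$$
W_b=E_i\oplus\Pi_i,\qquad \Pi_i=(N\cap K_i^\perp)/\R K_i.
$$
The two null lines of the plane $\Pi_i$ come from $\lambda$ and $\ell_i$. For
$w\in\tW_b$ define the shape operator $S_w$ on $T_bB$ by
$$
\langle S_wX,X'\rangle=\langle w,\partial_X\partial_{X'}\kappa\rangle.
$$
As $S_\kappa=-I$, the trace-free part $S^0_w$ depends only on the class of $w$
in $W_b$. Define a self-adjoint operator $Q$ on $W_b$ by
$$
\langle Qw,w\rangle=q(w):=\operatorname{tr}\,(S^0_w)^2\geq 0.
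$$
Since $q$ is semidefinite, $q(w)=0$ implies $Qw=0$.

The null planes in $\tW_b$ through $\kappa(b)$ form an $m_i$-sphere $\sS_b$.
These spheres are the fibers of a bundle $\sS\to B$. The natural map
$\sS\to\Lambda$ is a Legendre immersion, and $\lambda$ identifies a
neighborhood of $p$ in $\hM$ with an open subset of $\sS$. As for any tube, the
curvature spheres of $\sS$ at $\spn(\kappa,w)$ are $\kappa$, whose principal
space is tangent to the fiber, and the vectors $w+\mu\kappa$ with $\mu$ an
eigenvalue of $S_w$, whose principal spaces project isomorphically onto the
eigenspaces. We call $\spn(\kappa,w)$ \emph{singular} if $q(w)=0$, and write
$\sS^\circ$ for the set of nonsingular planes.

Write $Y(u_i)=cK_i$. By~\eqref{frame}, the eigenvalues of $S_{Y(v)}$ are
\begin{equation}\label{eigen}
-c\,[u_j,v]/[u_j,u_i],\quad\text{with multiplicity }m_j,\quad j\not\equiv i.
\end{equation}
These $g-1\geq 2$ numbers are distinct if $v\notin\R u_i$. It follows that
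\begin{equation}\label{nonzero}
S_w\neq 0\quad\text{for }0\neq w\in\lambda(p),
\end{equation}
and that, for $v\notin\R u_i$,
\begin{equation}\label{qY}
q(Y(v))=C(v)\,c^2,
\end{equation}
with $C(v)>0$ independent of the point of $\hM$. Along $D_i$ the form $q$ is
fixed and $dc=\rho c$. Differentiating~\eqref{qY} along $D_i$ therefore gives
$\langle QY(v),E_i\rangle=0$, that is,
\begin{equation}\label{QY}
QY(v)\in\Pi_i.
\end{equation}

\section{The plan of the proof}
In this section we assume the following three properties of $\hM$. They will be
verified in the next two sections.

\begin{itemize}
\item[(I)] For all $i$ and $p$, each fiber $\sS_b$ contains at most one
singular plane, and the identification near $p$ extends to an identification of
$\sS^\circ$ with an open subset of $\hM$, preserving $\lambda$ and $t_i$.
\item[(II)] There is a nonempty connected open set ${\mathcal O}\subset\hM$ on
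which all the planes $\ell_i(p)$ are nonsingular.
\item[(III)] If $u,v$ lie in the closed cone spanned by $u_j,u_{j+1}$ for some
$j$, then $\langle Y_p(u),Y_{p'}(v)\rangle\leq 0$ for all $p,p'\in\hM$.
\end{itemize}

Let $L_i(p)\subset\hM$ be the fiber of $\sS^\circ$ through $p$. By (I) and
(II), there are smooth maps $s_i=s_{i+g}:{\mathcal O}\to\hM$ with
$$
s_i(p)\in L_i(p),\qquad \lambda(s_i(p))=\ell_i(p).
$$
Let $Y^i$ be the positive multiple of $Y\circ s_i$ for which $Y^i(u_i)=Y(u_i)$.

\begin{lemma}\label{polygon}
We have $N(s_i(p))=N(p)$ for $p\in{\mathcal O}$. Moreover, after rescaling the
$u_j$ and $Y$, we may assume that
$$
U=\C,\qquad [u,v]=\operatorname{Im}(\bar uv),\qquad u_j=e^{\I j\pi/g},
$$
and that there is a smooth family of isometries $\Phi_p$,
$p\in{\mathcal O}$, from
$$
N_0=\C\otimes_\R\C,\qquad\langle u\otimes a,v\otimes b\rangle=[u,v][a,b],
$$
onto $N(p)$, such that
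\begin{equation}\label{Phi}
Y(u)=\Phi(u\otimes 1),\qquad Y^j(u)=\Phi(u_j\otimes\bar u_ju).
\end{equation}
The differential $d\Phi$ takes its values in $E$.
\end{lemma}

\begin{proof}
Fix $p\in{\mathcal O}$. By choosing a null plane complementary to $\lambda(p)$,
we can write $N(p)=U\otimes U'$, where $U'$ is another plane with an area form,
so that $\langle u\otimes a,v\otimes b\rangle=[u,v][a,b]$ and
$Y(u)=u\otimes a_0$. Then $\ell_i(p)=u_i\otimes U'$, and hence
$$
Y^i(u)=u_i\otimes\phi_i(u),\qquad \phi_i(u_i)=a_0,\qquad \phi_{i+g}=-\phi_i,
$$
for isomorphisms $\phi_i:U\to U'$. By (III),
$$
0\geq\langle Y(u_{i+1}),Y^i(u_{i+1})\rangle
=-[u_i,u_{i+1}]\,[\phi_i(u_i),\phi_i(u_{i+1})],
$$
so that $\phi_i$ preserves orientation.

Fix $0<k<g$. The vectors $\phi_i(u_{i+k})$ lie in the open half-plane
$[a_0,\cdot\,]>0$, and they are periodic in $i$. By (III) again,
$$
0\geq\langle Y^i(u_{i+k}),Y^{i+1}(u_{i+k+1})\rangle
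=[u_i,u_{i+1}]\,[\phi_i(u_{i+k}),\phi_{i+1}(u_{i+1+k})].
$$
Thus the angle from $a_0$ to $\phi_i(u_{i+k})$ is a nonincreasing periodic
function of $i$, and so it is constant. With $a_k=\phi_0(u_k)$ we obtain
\begin{equation}\label{grid}
\phi_i(u_{i+k})\in\R_+a_k\qquad\text{for all integers }i,k.
\end{equation}

In particular $u_{i+1}\otimes a_k$ is a positive multiple of
$Y^{i+1}(u_{i+k+1})$. So the function
$$
x\longmapsto\langle Y_x(u_{i+k}),u_{i+1}\otimes a_k\rangle
$$
is nonpositive on $\hM$ by (III), and it vanishes at $x=s_i(p)$
by~\eqref{grid}. Its differential vanishes there. By~\eqref{frame},
$$
E_l(s_i(p))\perp u_{i+1}\otimes a_k\qquad\text{if }l\not\equiv i+k.
$$
For a given $l$ this holds for $g-1\geq 2$ pairwise independent vectors $a_k$.
Hence $E(s_i(p))$ is orthogonal to $u_{i+1}\otimes U'$. It is also orthogonal
to $\lambda(s_i(p))=u_i\otimes U'$. This proves $N(s_i(p))=N(p)$.

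By~\eqref{grid}, the positive multiple $R$ of $\phi_1^{-1}\phi_0$ with
determinant one sends each ray $\R_+u_k$ to $\R_+u_{k+1}$. Then $R^g$ reverses
at least three lines, so $R^g=-I$. Therefore $R$ is the rotation by $\pi/g$ for
some inner product on $U$, and we can normalize $U$ and the $u_j$ as stated.
Identify $U'$ with $\C$ by $\phi_0$. By~\eqref{grid} the map
$u\mapsto\phi_i(u_iu)$ preserves at least three lines, and it fixes $1$. So
$\phi_i(u)=\bar u_iu$. Thus~\eqref{Phi} defines a linear map $\Phi_p$ that
multiplies inner products by a positive factor. It is smooth in $p$, being
determined by $Y^0$ and $Y^1$, and rescaling $Y$ makes it an isometry.

Finally, let $\nabla$ denote the $N$-component of $d$. By~\eqref{frame},
$\nabla Y=\rho Y$. Since $N\circ s_j=N$, the same equation at $s_j(p)$ gives
$\nabla Y^j=\rho^jY^j$ for some $1$-form $\rho^j$. Evaluating on $u_j$ shows
that $\rho^j=\rho$. Hence $\nabla\Phi=\rho\Phi$. As $\Phi$ is an isometry,
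$\rho=0$.
\end{proof}

For $u\in\C$ put
$$
\eta(u)=(\I u)\otimes 1+u\otimes\I\in N_0.
$$
Then $\langle\eta(u),\eta(u)\rangle=-2|u|^2$. We will show that $\Phi(\eta(u))$
is constant.

\begin{lemma}\label{center}
The vector $\Phi(\eta(u_i))$ is constant along $D_i$.
\end{lemma}

\begin{proof}
Let $v=\I u_i$, $y=Y(v)$ and $z=Y^i(v)$. Then $y+z=\Phi(\eta(u_i))$ and
$\langle y,z\rangle=-1$. The classes of $y$ and $z$ form a null basis of
$\Pi_i(p)$, which equals $\Pi_i(s_i(p))$ by Lemma~\ref{polygon}.
Applying~\eqref{QY} at $p$ and at $s_i(p)$, we see that $Q$ preserves this
plane. Since $Y^i(u_i)=Y(u_i)$, equation~\eqref{qY} gives $q(y)=q(z)$. With
$\alpha=-\langle Qy,z\rangle$ we find
$$
Qy=\alpha y-q(y)z,\qquad Qz=\alpha z-q(y)y.
$$
So $y+z$ is a timelike eigenvector of $Q$.

There is only one timelike eigenline. Indeed, two independent timelike
eigenvectors in the Lorentzian space $W_b$ are not orthogonal, and so have the
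same eigenvalue. On the plane they span, $q$ would vanish on two null lines,
contrary to (I).

Since $Q$ is fixed along $D_i$, the derivative of $y+z$ along $D_i$ lies in
$\spn(y+z,K_i)\subset N$. By Lemma~\ref{polygon} it also lies in $E$. Hence it
is zero.
\end{proof}

\begin{lemma}\label{plane}
For every $u\in\C$, the vector $\Phi(\eta(u))$ is constant on ${\mathcal O}$.
\end{lemma}

\begin{proof}
Choose $y_0=v\otimes1$ with $v$ on none of the lines $\R u_j$. Then
$d\Phi(y_0):T_p\hM\to E$ is an isomorphism. For $y\in N_0$ let
$H_y=d\Phi(y)\circ d\Phi(y_0)^{-1}$, an endomorphism of $E$. The exterior
derivative of $\langle d\Phi(y),\Phi(y')\rangle=0$ says that $H_y^{tr}H_{y'}$
is symmetric. Taking first $y'=y_0$, we see that the $H_y$ are symmetric, and
then that they commute. Therefore $T_p\hM$ has a basis of vectors $X$ for which
$$
d\Phi(y)(X)=\beta(y)\,\epsilon\qquad\text{for all }y\in N_0,
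$$
with $\beta\in N_0^*$ and $\epsilon\in E$ depending on $X$. It suffices to
prove that $\beta(\eta(u))=0$. Write $\beta(u\otimes a)=[Tu,a]$, with
$T:\C\to\C$ real linear.

The map $dY(X):U\to E$ has rank at most one. By~\eqref{frame}, $X$ must lie in
a single $D_i$, $1\leq i\leq g$. We may take $\epsilon=e_i(X)$, and then
$[Tu,1]=[u_i,u]$. Thus $Tu_i$ is real and $\operatorname{Im}T(\I u_i)=-1$.
Lemma~\ref{center} gives
$$
0=\beta(\eta(u_i))=1+Tu_i.
$$
Consequently $\det T=[Tu_i,T(\I u_i)]=1$.

For each $j$ the map $dY^j(X):U\to E$ also has rank at most one.
By~\eqref{frame} at $s_j(p)$, the vector $ds_j(X)$ lies in a single $D_l$, so
that $dY^j(X)$ kills $u_l$. By~\eqref{Phi}, $Tu_j\in\R u_{l-j}$. Hence $T$
permutes the $g$ lines $\R u_j$. It preserves their cyclic order, so it acts on
them as a rotation does. Since $g\geq3$, $T$ is a multiple of that rotation,
and so it is complex linear. Therefore
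$$
\beta(\eta(u))=[\I Tu,1]+[Tu,\I]=0.\qedhere
$$
\end{proof}

The outcome of this section is the following.

\begin{proposition}\label{plan}
If {\rm (I)}, {\rm (II)} and {\rm (III)} hold, then $M$ is Lie equivalent to an
isoparametric hypersurface.
\end{proposition}

\begin{proof}
Let $P(u)$ be the constant value of $\Phi(\eta(u))$. On ${\mathcal O}$ we have
$\langle K_j,P(u_j)\rangle=0$ by~\eqref{Phi}, and by analyticity this holds on
all of $\hM$. Choose $A\in O(V)$ with $AP(u)=(\sqrt2\,\I u,0)$ for all $u$. The
$\C$-component of $AK_j$ is then a real multiple of $u_j$, so the focal times
of $A\lambda$ are the numbers $j\pi/g$. Compose $A$ with the rotation of $\C$
by $-\pi/(2g)$. Now $0$ is not a focal time, so $p\mapsto\gamma_p(0)$ is an
immersion, and its principal curvatures are the constants
$\cot((2j-1)\pi/(2g))$.
\end{proof}

\section{The extension along the curvature surfaces}
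We keep the notation $\kappa:B\to V$ and $\sS\to B$, attached to an index $i$
and a point $p\in\hM$. The first two lemmas need no further hypothesis.

\begin{lemma}\label{continue}
If $\spn(\kappa(b),w)\in\sS^\circ$, then $S_w$ has exactly $g-1$ distinct
eigenvalues, and
\begin{equation}\label{cubic}
\langle w+\mu\kappa(b),\partial_X^3\kappa(b)\rangle=0\qquad\text{whenever }S_wX=\mu X.
\end{equation}
Moreover, $\sS^\circ$ is proper Dupin with $g$ curvature spheres.
\end{lemma}

\begin{proof}
On an open subset of $\sS$ where the multiplicities are constant,
\eqref{cubic} is equivalent to the Dupin condition. To see this, let
$K=w+\mu\kappa$ be a curvature sphere and $Z$ a principal vector field for it,
lying over the eigenvector $X$. Write $ZK=aK+a'\kappa$. The Dupin condition is
$a'=0$. Differentiating $\langle K,Z\kappa\rangle=0$ twice along $Z$ gives
$\langle K,Z^2\kappa\rangle=0$ and
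$$
\langle K,Z^3\kappa\rangle=-a'\langle\kappa,Z^2\kappa\rangle=a'\,|Z\kappa|^2.
$$
The left side equals $\langle K,\partial_X^3\kappa\rangle$, because
$K\in\tW$ and $S_KX=0$. This proves the equivalence. As $\kappa$ itself is
constant along the fibers, the last assertion of the lemma follows from the
others.

The pairs $(b,w)$, with $w\in\tW_b\setminus\R\kappa(b)$ null, form an analytic
manifold with two components, interchanged by $w\mapsto-w$. It suffices to
treat one component ${\mathcal N}$. Let $h$ be the mean of the eigenvalues of
$S_w$. By~\eqref{eigen}, on a nonempty open subset of ${\mathcal N}$ these
eigenvalues are $h+c_j\sqrt{q(w)}$, $j\not\equiv i$, for distinct constants
$c_j$. For a real parameter $f$ put
$$
\mu_j=h+c_jf,\qquad \pi_j=\prod_{l\not\equiv i,j}(S_w-\mu_lI).
$$
Let ${\mathcal P}(b,w,f)$ be the sum of the squares of all the coefficients of
the polynomials
$$
\det(\tau I-S_w)-\prod_{j\not\equiv i}(\tau-\mu_j)^{m_j}
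\qquad\text{and}\qquad
\langle w+\mu_j\kappa,\partial^3_{\pi_jX}\kappa\rangle,\quad j\not\equiv i,
$$
in the variables $\tau$ and $X$, respectively. It is a polynomial in $f$ with
coefficients analytic on ${\mathcal N}$. Hence
$$
{\mathcal P}(b,w,\sqrt{q(w)})\;{\mathcal P}(b,w,-\sqrt{q(w)})
$$
is analytic on ${\mathcal N}$. The first factor vanishes on a nonempty open
set, so at every point of ${\mathcal N}$ one of the two factors vanishes. When
$q(w)>0$, the corresponding $\mu_j$ are distinct and are the eigenvalues of
$S_w$, and $\pi_j$ is a nonzero multiple of the eigenprojection. The lemma
follows.
\end{proof}

\begin{lemma}\label{umbilic}
A singular plane contains a null vector $w_0\neq0$ such that
$\langle w_0,K_i\rangle=0$ on all of $\hM$. Any null vector $w_0\neq 0$ with
this property has $S_{w_0}=0$ everywhere and lies in none of the planes
$\lambda(x)$, $x\in\hM$.
\end{lemma}

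\begin{proof}
The second assertion follows from the definition of $S_{w_0}$
and~\eqref{nonzero}.

For the first, choose affine coordinates on $B$ so that the singular plane lies
over $0$ and the metric at $0$ is the standard one. The plane contains a vector
$w_0\notin\R\kappa(0)$ with $S_{w_0}=0$. Then
$\varphi=\langle w_0,\kappa\rangle$ vanishes to order at least three at $0$. By
analyticity it is enough to show that $\varphi\equiv0$. Suppose not, and let
$F$ be its leading homogeneous part, of degree $k\geq 3$.

Changing the sign of $w_0$ if necessary, we may assume that the maximum of $F$
on the unit sphere is positive. Let it be attained at $\theta$. Then
$\operatorname{grad}F(\theta)=kF(\theta)\theta$. It follows that $\theta$ is an
eigenvector of the Hessian $\partial^2F(\theta)$, with eigenvalue
$k(k-1)F(\theta)$, whereas $\partial^2F(\theta)\leq kF(\theta)$ on
$\theta^\perp$. So the largest eigenvalue is simple. Since $\dim B\geq2$, the
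Hessian is not scalar.

At $b=r\theta$, with $r>0$ small, the inner products of $w_0$ with $\kappa$ and
with its first derivatives are $O(r^{k-1})$. Hence there is $w'\in\tW_b$ with
$w'=w_0+O(r^{k-1})$, and then $\langle w',w'\rangle=O(r^{k-1})$. Take a smooth
null section $z$ of $\tW$ with $\langle z(0),w_0\rangle\neq0$. The vector
$$
w=w'-\frac{\langle w',w'\rangle}{2\langle w',z\rangle}\,z\in\tW_b
$$
is null, and $w=w_0+O(r^{k-1})$. Therefore, as $r\to0$,
$$
r^{2-k}S_w\to\partial^2F(\theta),\qquad
r^{3-k}\langle w,\partial^3\kappa(b)\rangle\to\partial^3F(\theta).
$$
For small $r$, then, $\spn(\kappa(b),w)$ is nonsingular. The largest eigenvalue
$\mu$ of $S_w$ is $O(r^{k-2})$, and it has an eigenvector $X$ tending to
$\theta$. Multiply~\eqref{cubic} by $r^{3-k}$ and let $r\to0$. We get
$$
0=\partial^3_\theta F(\theta)=k(k-1)(k-2)F(\theta),
$$
which is absurd.
\end{proof}

We now introduce the following condition. By analyticity it makes no difference
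whether it is imposed on $M$ or on $\hM$.
\begin{itemize}
\item[$(*)$] No $K_i$ is everywhere orthogonal to a fixed $2$-plane of $V$ that
contains a nonzero null vector.
\end{itemize}

\begin{proposition}\label{extend}
Condition $(*)$ implies {\rm (I)} and {\rm (II)}.
\end{proposition}

\begin{proof}
Two singular planes in one fiber meet only in $\R\kappa(b)$. By
Lemma~\ref{umbilic} they would give two independent null vectors orthogonal to
$K_i$, contrary to $(*)$. So each fiber of $\sS^\circ\to B$ is a sphere of
positive dimension with at most one point removed, and $\sS^\circ$ is
connected. By Lemma~\ref{continue} it is proper Dupin with $g$ curvature
spheres. Number its focal times so that $t_i$ is the given function on $B$.
Taking germs defines a local diffeomorphism $\sS^\circ\to\hM$. It is injective,
since a point of $\sS$ is determined by its plane and by $\kappa(b)$. This
proves (I).

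For (II), it suffices to show that for each $i$ the open set where $\ell_i$ is
nonsingular is dense. Suppose that $\ell_i$ is singular on a nonempty open set
$\Omega$. By Lemma~\ref{umbilic} and $(*)$, we have $\ell_i=\spn(K_i,w_0)$ on
$\Omega$ for one fixed null vector $w_0$. Take $p\in\Omega$ and $B$ so small
that every fiber meets $\Omega$. At a point of $\Omega$ over $b$, the plane
$\Pi_i$ has the null basis $y=Y(v),w_0$, where $v\notin\R u_i$. Now
$Qy\in\Pi_i$ by~\eqref{QY}, and
$\langle Qy,w_0\rangle=\langle y,Qw_0\rangle=0$. So $Qy\in\R w_0$. These
vectors $y$ fill an open subset of the light cone of $W_b$, and hence span
$W_b$. Therefore $Q(W_b)\subset\R w_0$, and
\begin{equation}\label{umb}
S^0_w=0\qquad\text{for all }w\in\tW_b\cap w_0^\perp.
\end{equation}

The space $w_0^\perp/\R w_0$ has signature $(n,1)$, and its null lines form a
conformal sphere $S^{n-1}$. By the last assertion of Lemma~\ref{umbilic},
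$\kappa\notin\R w_0$, so that $\kappa$ defines an immersion of $B$ into this
sphere. Equation~\eqref{umb} says that the immersion is totally umbilic. Since
$2\leq\dim B\leq n-2$, its image lies in a hypersphere. Thus $K_i$ is
orthogonal to a fixed vector independent of $w_0$, which contradicts $(*)$.
\end{proof}

\section{The distance estimate}\label{dist}
Throughout this section we assume $(*)$, so that the sets $L_k(p)$ are defined.
By (I), each of them lies in an open subset of $\hM$ that is fibered by such
sets. The functions $t_k$ and $K_k$ are constant on $L_k(p)$, and $\lambda$ is
injective on it.

Fix $p\in\hM$, and let
$$
G=\{(p_1,\dots,p_g):p_k\in L_k(p_{k-1})\text{ for }1\leq k\leq g\},\qquad p_0=p.
$$
Adding one point at a time, we see that $G$ is a manifold of dimension
$m_1+\cdots+m_g=n-1$. Let $\Theta:G\to\hM$ be the map
$(p_1,\dots,p_g)\mapsto p_g$. For an element of $G$ put
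$$
\tau_k=t_k(p_{k-1})=t_k(p_k),\qquad\text{so that}\quad\tau_1<\cdots<\tau_g.
$$
The geodesics $\gamma_{p_{k-1}}$ and $\gamma_{p_k}$ meet at time $\tau_k$.
Hence there is a unit speed broken geodesic $\Gamma:\R\to S^n$ that follows
$\gamma_p$ until time $\tau_1$, follows $\gamma_{p_k}$ on
$[\tau_k,\tau_{k+1}]$ for $1\leq k<g$, and follows $\gamma_{p_g}$ after time
$\tau_g$.

\begin{lemma}\label{proper}
The map $\Theta$ is proper.
\end{lemma}

\begin{proof}
Suppose that $(p_1^\nu,\dots,p_g^\nu)$ has no convergent subsequence in $G$,
while $p_g^\nu\to p'\in\hM$. After passing to a subsequence, there is $k$ with
$1\leq k<g$ such that $p^\nu_{k-1}$ converges to a point $p_{k-1}$, but
$p_k^\nu$ has no convergent subsequence. Consider the bundle $\sS$ attached to
$k$ and $p_{k-1}$. Its fibers are compact, so we may assume that $p_k^\nu$
converges in $\sS$, necessarily to a singular plane. Let $w_0$ be the vector
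given by Lemma~\ref{umbilic}, scaled so that
$$
w_0=(e^{\I\sigma},y),\qquad t_k(p_{k-1})<\sigma<t_k(p_{k-1})+\pi.
$$
Since $S_{w_0}=0$, all the curvature spheres at $p_k^\nu$ other than $K_k$ tend
to $\R w_0$. Hence $\tau^\nu_{k+1}\to\sigma$ and
$\Gamma^\nu(\tau^\nu_{k+1})\to y$. Following $\Gamma^\nu$ up to time
$\tau_g^\nu$ and passing to the limit, we obtain
\begin{equation}\label{near}
d(\gamma_{p'}(t_g(p')),y)\leq t_g(p')-\sigma.
\end{equation}

On the other hand, for $x\in\hM$ the function
$$
h_x(t)=\langle(e^{\I t},\gamma_x(t)),w_0\rangle=\cos d(\gamma_x(t),y)-\cos(t-\sigma)
$$
is a linear combination of $\cos t$ and $\sin t$ that vanishes at $t_k(x)$. So
$h_x(t)=-a(x)\sin(t-t_k(x))$ for some number $a(x)$. By Lemma~\ref{umbilic},
$w_0\notin\lambda(x)$. This means $\gamma_x(\sigma)\neq y$, and so
$h_x(\sigma)<0$ for every $x$. As $\hM$ is connected, it follows that
$$
0<\sigma-t_k(x)<\pi\quad\text{and}\quad a(x)>0\qquad\text{for all }x\in\hM.
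$$
Take $x=p'$ and $t=t_g(p')$. Since $1\leq k<g$, we have $0<t-t_k(p')<\pi$. Thus
$h_{p'}(t)<0$ and $|t-\sigma|<\pi$, whence $d(\gamma_{p'}(t),y)>|t-\sigma|$.
This contradicts~\eqref{near}.
\end{proof}

\begin{lemma}\label{onto}
The map $\Theta$ is onto.
\end{lemma}

\begin{proof}
Suppose that $\Theta(p_1,\dots,p_g)=p$. Choose $s$ with $t_0(p)<s<t_1(p)$. Then
$s<\tau_1<\tau_g<s+\pi$, and
$$
\Gamma(s+\pi)=\gamma_p(s+\pi)=-\Gamma(s).
$$
A path of length $\pi$ between antipodal points is an unbroken geodesic. So all
the $\gamma_{p_k}$ coincide, and therefore $p_k=p_{k-1}$ for every $k$. Thus
$\Theta^{-1}(p)$ consists of the single point $(p,\dots,p)$.

The tangent vectors to $G$ at this point are the $g$-tuples
$$
(X_1,\,X_1+X_2,\,\dots,\,X_1+\cdots+X_g),\qquad X_k\in D_k,
$$
so $d\Theta$ is an isomorphism there. Since $\Theta$ is proper and $\hM$ is
connected, $\Theta$ has a degree modulo two, and we have shown that it is one.
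\end{proof}

\begin{proposition}\label{estimate}
Assume $(*)$. For $p,p'\in\hM$, $s\in[t_j(p),t_{j+1}(p)]$ and
$s'\in[t_j(p'),t_{j+1}(p')]$ we have
$$
|s-s'|\leq d(\gamma_p(s),\gamma_{p'}(s')).
$$
Consequently {\rm (III)} holds.
\end{proposition}

\begin{proof}
After shifting the numbering we may take $j=0$. By Lemma~\ref{onto} there is an
element of $G$ with $p_g=p'$. Since $s\leq\tau_1$ and $s'+\pi\geq\tau_g$, its
broken geodesic joins $\gamma_p(s)$ to $-\gamma_{p'}(s')$ in time $s'+\pi-s$.
Hence
$$
\pi-d(\gamma_p(s),\gamma_{p'}(s'))\leq s'+\pi-s.
$$
Interchanging $p$ and $p'$ gives the other half of the inequality. Property
(III) now follows from~\eqref{cos}.
\end{proof}

\section{The classification}
\begin{theorem}\label{main}
Let $M$ be a connected proper Dupin hypersurface immersed in $S^n$, with
$g\geq3$ distinct principal curvatures and constant Lie curvatures. If $M$ is
compact or irreducible, then it is Lie equivalent to an isoparametric
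hypersurface. In particular, $g=3,4$ or $6$.
\end{theorem}

\begin{proof}
By Propositions~\ref{plan},~\ref{extend} and~\ref{estimate}, we need only
verify $(*)$. If $M$ is irreducible, this is Proposition~\ref{pinkall}.

Let $M$ be compact, and suppose that a null vector $w_0\neq0$ is orthogonal to
$K_i$. A leaf of $D_i$ in $M$ is a component of a fiber of the constant rank
map $K_i$, and so it is compact. The space $\tW_b$ is constant along the leaf,
and $\lambda$ maps the leaf into the connected sphere $\sS_b$ by a local
diffeomorphism, hence onto it. Since $w_0$ is a null vector of $\tW_b$, it lies
in a plane of $\sS_b$, and so in some $\lambda(x)$. This contradicts
Lemma~\ref{umbilic}, and $(*)$ holds.

The values of $g$ are given by M\"unzner's theorem~\cite{Mu}.
\end{proof}

An isoparametric hypersurface is an open subset of a compact one~\cite{Mu}, and
a compact proper Dupin hypersurface with $g\geq3$ is irreducible~\cite{CCJ2}.
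By Propositions~\ref{analytic} and~\ref{pinkall}, so are its open subsets.
Hence Theorem~\ref{main} has a converse, and we obtain a local
characterization.

\begin{corollary}
A connected hypersurface in $S^n$ with $g\geq3$ distinct principal curvatures
at each point is Lie equivalent to an isoparametric hypersurface if and only if
it is proper Dupin, irreducible, and has constant Lie curvatures.
\end{corollary}

By~\cite{CCJ1},~\cite{Ch2},~\cite{Ch3},~\cite{Ch4}, an isoparametric
hypersurface with $g=4$ is of OT-FKM type, or else belongs to one of two
homogeneous families, with multiplicity pairs $(2,2)$ and $(4,5)$. This gives
the following.

\begin{corollary}
A compact or irreducible connected proper Dupin hypersurface with four
principal curvatures and constant Lie curvature is Lie equivalent to an open
subset of an isoparametric hypersurface that is of OT-FKM type, or is
homogeneous with multiplicity pair $(2,2)$ or $(4,5)$.
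\end{corollary}

When all multiplicities exceed one, the Dupin condition need not be assumed.
For the pair $(3,4)$, the theorem of~\cite{Ch2} therefore takes the following
form.

\begin{corollary}
Let $M$ be a connected hypersurface in $S^{15}$ that has at each point four
distinct principal curvatures, of multiplicities $3,3,4,4$ in some order, and
suppose that their cross-ratio is constant. If $M$ is compact or irreducible,
then it is Lie equivalent to an open subset of an isoparametric hypersurface of
OT-FKM type.
\end{corollary}

\section{Concluding remarks}
The hypotheses of Theorem~\ref{main} cannot be dropped. The compact examples
of~\cite{PT} and~\cite{MO} show that the Lie curvatures must be assumed
constant. The flat Laguerre isoparametric hypersurfaces described in~\cite{LQW}
are proper Dupin with constant Lie curvatures, and they exist for every $g$ and
all multiplicities; they are noncompact and reducible.

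The constancy of the Lie curvatures enters twice. In Lemma~\ref{continue} it
ensures that the curvature spheres other than $K_i$ can collide along a
curvature surface only all at once. In Lemma~\ref{polygon} it supplies the
space $N$, and hence the points $s_i(p)$ at which the distance estimate is
sharp. Without it, the classification of compact proper Dupin hypersurfaces
with $g=4$ or $6$ is not addressed here. For $g=6$ one may also ask whether the
constancy of a single Lie curvature is enough; our argument needs all of them.

\end{document}
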